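# Weight Systems and the List Edge Coloring Conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We use a non-vanishing theorem for the $so(3)$ weight system and its $d$-valent analogue to prove the List Edge Coloring Conjecture for almost all graphs of any given maximum degree.

**Contents.** 1. Introduction. 2. Understanding $W$ on a single graph. 3. Understanding $\epsilon^{\otimes4}$. 4. Understanding $W$ on a random graph. 5. Understanding graphs of bounded degree.

## 1. Introduction

We begin with a way of turning graphs into tensors. Fix $d\ge3$. Let $V=\mathbb R^d$, let $\epsilon$ be the determinant, regarded as a $d$-linear form on $V$, and let $\delta=\sum_a e_a\otimes e_a$.

A *configuration* $G$ has $n$ labeled vertices, each carrying $d$ numbered stubs. Some stubs are joined in pairs to form edges, and the remaining $k$ are called *legs*. Put $\epsilon$ on every vertex and $\delta$ on every edge, and contract. What is left is a tensor
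$$W(G)\in V^{\otimes k}.$$
A graph with all degrees at most $d$ becomes a configuration once its vertices are padded with legs. Whether $W(G)$ vanishes does not depend on how the stubs are numbered.

For $d=3$ the form $\epsilon$ is the structure tensor of $so(3)$, and $W$ is the weight system of that Lie algebra. Following Penrose [Pe], Bar-Natan [BN] recast the Four Color Theorem as a statement about its non-vanishing. The link is that $W$ counts edge colorings with signs, and in the plane the signs all agree. Off the plane they may cancel completely, as they do for $K_{3,3}$. We will show that randomness can take the place of planarity in preventing this.

A graph is *$d$-edge-choosable* if, whenever each edge is given a list of $d$ colors, the edges can be colored from their lists so that adjacent edges get different colors. The least such $d$ is written $\chi'_\ell$. The List Edge Coloring Conjecture (see [JT]) asserts that $\chi'_\ell$ always equals the chromatic index $\chi'$.

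**Theorem 1.** *Fix $d\ge3$, and consider simple graphs on $n$ labeled vertices as $n\to\infty$.*

1. *Among the graphs with all degrees at most $d$, the proportion with $\chi'_\ell=\chi'=d$ tends to $1$.*
2. *For $n$ even, among the $d$-regular graphs the proportion with $\chi'_\ell=\chi'=d$ is at least $\frac13-o(1)$.*

The conjecture is known for bipartite graphs [Ga], for regular planar graphs with $\chi'$ equal to the degree [EG], for some complete graphs [HJ, Sc], and for graphs whose maximum degree is large compared with their density [BKW]. These form a vanishing fraction of the graphs in theorem 1. General bounds need extra colors: $d+o(d)$ as $d\to\infty$ [Ka, MR], and $d+1$ for large girth [Ko]. For ordinary colorings, almost all $d$-regular graphs of even order have $\chi'=d$ [RW]. To my knowledge, the list version was not known for a positive proportion of graphs in either part of the theorem, for any $d\ge3$.

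We do not prove the conjecture for all graphs, and in the regular case we fall short of "almost all".

The theorem rests on two propositions, which occupy sections 2 and 4. The first is known for regular graphs. The second is the new ingredient.

**Proposition 1.1.** (Alon [A1], Ellingham–Goddyn [EG].) *If $G$ is simple and $W(G)\ne0$, then $G$ is $d$-edge-choosable.*

**Proposition 1.2.** *Fix $k\ge0$ and the parity of $n$, with $dn-k$ even. Let*
$$D=\int_{O(d)}(\det g)^n(\operatorname{tr}g)^k\,dg$$
*be the dimension of the space of tensors in $V^{\otimes k}$ on which $O(d)$ acts by $\det^n$. For a uniformly random configuration $G$ with $k$ legs,*
$$\liminf_{n\to\infty}\ \mathbb P\big(W(G)\neq0\ \big|\ G\text{ is simple}\big)\ \ge\ \frac{D}{D+2}.$$

If $k=0$ and $n$ is even, then $D=1$, and all simple $d$-regular graphs arise from equally many configurations. So part 2 of the theorem follows at once. Part 1 holds because a typical graph of bounded degree has many legs, which makes $D$ large. The details are in section 5.

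**Remark 1.3.** Proposition 1.2 comes from comparing the second and fourth moments of $|W|$. The fourth moment is governed by the maximum of $\epsilon^{\otimes4}$ on the unit sphere of $V^{\otimes4}$. Up to a factor, this form is Cayley's first hyperdeterminant. Section 3 proves the sharp Hadamard-type inequality for it.

### 1.1. Acknowledgement

Several ideas below are borrowed. Proposition 1.1 is an instance of the Alon–Tarsi method [AT]. The configuration model is from [Bo], and conditioning on short cycles is from [RW] and [Ja]. The first step of section 3 is that of Kempf and Ness [KN]. Bounding an antisymmetric overlap by a linear program built on partial transposition is an idea from quantum information theory; see [CSW] and [Ra].

## 2. Understanding $W$ on a single graph

We use the Combinatorial Nullstellensatz [A2]. It says that if a polynomial $f$ of degree $\sum t_e$ has a non-zero coefficient at $\prod x_e^{t_e}$, and $|L_e|>t_e$ for all $e$, then $f$ does not vanish identically on $\prod L_e$.

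*Proof of proposition 1.1.* Regard the colors as real numbers, and put $\nu(x)=(1,x,\dots,x^{d-1})$. The coefficient of $x^{d-1}$ in $\nu(x)\otimes\nu(x)$ is
$$J=\sum_a e_a\otimes e_{d+1-a}.$$
This tensor is symmetric and non-degenerate, so $J=(g\otimes g)\delta$ for some $g\in GL_d(\mathbb C)$. Define $W_J$ like $W$, but with $J$ on the edges. As multilinear forms in the legs,
$$W_J(gw_1,\dots,gw_k)=(\det g)^n\,W(w_1,\dots,w_k).$$
Hence $W_J$ is non-zero on some assignment of standard basis vectors to the legs.

Fix such an assignment, and put $\nu(x_e)$ on both stubs of each edge $e$. Let $f$ be the product, over the vertices, of the determinants of the $d$ vectors found there. Each determinant is homogeneous, and hence so is $f$. Its coefficient at $\prod x_e^{d-1}$ is the non-zero value of $W_J$ just chosen.

So $f\ne0$ for some choice of the $x_e$ from their lists. This choice is a proper coloring, since two equal colors at a vertex would give a determinant with two equal columns. ∎

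## 3. Understanding $\epsilon^{\otimes4}$

For even $p$, the $d$-linear form $T_p=\epsilon^{\otimes p}$ on $V^{\otimes p}$ is symmetric. Write $T_p(x)=T_p(x,\dots,x)$. Let $t_p$ be the maximum of $|T_p(x)|$ on the unit sphere, and let $\mathcal M_p$ be the set where it is attained.

For $p=2$ we have $T_2(z)=d!\det z$. The AM–GM inequality for singular values gives
$$t_2=d!\,d^{-d/2},\qquad \mathcal M_2=d^{-1/2}\,O(d).$$

**Lemma 3.1.** *We have $t_4=t_2^2$. The set $\mathcal M_4$ consists of the tensors $z\otimes z'$ with $z,z'\in\mathcal M_2$, taken for each of the three ways of splitting the four factors into two pairs.*

For a $d\times d$ matrix $O$, let $O_i$ denote $O$ acting on the $i$th factor. Call a unit vector $x\in V^{\otimes4}$ *balanced* if $\langle x,O_ix\rangle=0$ for every $i$ and every traceless $O$.

Give $\Lambda^sV$ the inner product for which the wedges of standard basis vectors are orthonormal. Let $x^s\in(\Lambda^sV)^{\otimes4}$ be the result of wedging $s$ copies of $x$, factor by factor. Then $|x^0|=1$ and $|x^d|=|T_4(x)|$.

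*Proof of lemma 3.1.* Since $T_4(z\otimes z')=T_2(z)T_2(z')$, we have $t_4\ge t_2^2$.

Let $x\in\mathcal M_4$. For traceless $O$ we have $T_4(e^{tO_i}x)=T_4(x)$, so $|e^{tO_i}x|$ must be smallest at $t=0$. Thus $x$ is balanced. As $\prod_{s=0}^{d-1}\frac{(s+1)(d-s)}{d}=t_2^2$, the next two lemmas finish the proof. ∎

**Lemma 3.2.** *If $x$ is balanced and $0\le s<d$, then*
$$|x^{s+1}|\le \frac{(s+1)(d-s)}{d}\,|x^s|.$$
*If equality holds for $s=1$, then*
$$\langle x,O_iO'_jO''_l\,x\rangle=0\quad\text{for distinct }i,j,l\text{ and traceless }O,O',O''.\tag{1}$$

**Lemma 3.3.** *A balanced $x$ satisfying (1) equals $z\otimes z'$ with $z,z'\in\mathcal M_2$, after a reordering of the factors.*

*Proof of lemma 3.2.* We may assume that $s\ge1$ and $x^s\ne0$. Put
$$r=d-s,\qquad c=\frac{(s+1)r}{d},\qquad R=\frac{|x^{s+1}|^2}{|x^s|^2},\qquad \xi=\frac{x\otimes x^s}{|x^s|}\in(V\otimes\Lambda^sV)^{\otimes4}.$$
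We must show that $R\le c^2$. We write $\langle Z\rangle$ for $\langle\xi,Z\xi\rangle$.

Let $w:V\otimes\Lambda^s\to\Lambda^{s+1}$ be the wedge product and $b:V\otimes\Lambda^s\to\Lambda^{s-1}$ the contraction. Let $\iota_a$ be contraction with $e_a$, and let $E_{aa'}$ be the matrix units. Then
$$A:=w^*w=\sum E_{aa'}\otimes\iota_a\iota_{a'}^*,\qquad B:=b^*b=\sum E_{aa'}\otimes\iota_a^*\iota_{a'}.$$
Since $ww^*=s+1$, the operator $A$ is $s+1$ times the projection onto $\Lambda^{s+1}\subset V\otimes\Lambda^s$. Since $bb^*=r+1$, the eigenvalues of $1-B$ are $1$ and $-r$.

Let $A_i$ and $B_i$ act on the $i$th factor. Decompose $\xi$ into joint eigenvectors of the four operators $1-B_i$. The squared norms of the components form a probability distribution. Let $j\in\{0,\dots,4\}$ be the random number of eigenvalues equal to $-r$. We compute three expectations.

*First.* The relation $\iota_a\iota_{a'}^*+\iota_{a'}^*\iota_a=\delta_{aa'}$ shows that transposing the $V$ factor of $A$ gives $1-B$. Since $x$ is real, $\langle x,Zx\rangle=\langle x,Z^Tx\rangle$ for every operator $Z$. Therefore
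$$\Big\langle\prod_{i\in S}A_i\Big\rangle=\Big\langle\prod_{i\in S}(1-B_i)\Big\rangle\qquad\text{for all }S\subset\{1,2,3,4\}.\tag{2}$$
For $S=\{1,2,3,4\}$ this reads
$$\mathbb E\,(-r)^j=R.\tag{3}$$

*Second.* The tensor $x^{\otimes(s+1)}\in(V^{\otimes(s+1)})^{\otimes4}$ is unchanged when one permutation is applied in all four factors. So once it has been antisymmetrized in three factors, it is antisymmetric in the fourth. It follows that the left side of (2) equals $R/(s+1)$ whenever $|S|=3$. Summing over the four such $S$ gives
$$\mathbb E\big[(4-j)(-r)^j+j(-r)^{j-1}\big]=\frac{4R}{s+1}.$$
With (3), this becomes
$$\mathbb E\,j(-r)^j=\frac{4rsR}{(r+1)(s+1)}.\tag{4}$$

*Third.* As $x$ is balanced, $\langle x,(E_{aa'})_ix\rangle=\delta_{aa'}/d$. Also $\sum_a\iota_a^*\iota_a=s$ on $\Lambda^s$. So $\langle B_i\rangle=s/d$, and
$$\mathbb E\,j=\frac{4s}{d(r+1)}.\tag{5}$$

Now observe that
$$(-r)^j\Big(1-\frac{j(r^2-1)}{4r^2}\Big)\ \le\ 1+\frac{j(r^2-1)}4.\tag{6}$$
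For $j=0,2,4$ the two sides agree, with values $1$, $\frac{r^2+1}2$ and $r^2$. For $j=1,3$ the left side is negative. Taking expectations and using (3)–(5), we get
$$R\Big(1-\frac{s(r-1)}{r(s+1)}\Big)\le1+\frac{s(r-1)}d.$$
Since $r+s=d$, this says $R/c\le c$, as required.

If equality holds, then $j$ is never odd. For $s=1$, identify $V\otimes\Lambda^1$ with the space of matrices. Then $b$ is the trace, and $j$ counts the factors in which a component of $\xi=x\otimes x$ is scalar rather than traceless. The absence of components with $j=1$ is exactly (1). ∎

*Proof of lemma 3.3.* Call two distinct factors $i,j$ *linked* if $\langle x,O_iO'_jx\rangle\ne0$ for some traceless $O,O'$. We claim that no factor is linked to two others. By symmetry it suffices to show that $1$ is not linked to both $3$ and $4$.

Write $x$ as a $d^2\times d^2$ matrix $X$, with rows indexed by factors $1,2$. For orthonormal $u,v\in V$, put $O=uv^T$ and $N=X^T(O\otimes I)X$. Then $N$ has rank at most $d$. Its inner product with $O'\otimes O''$ is $\langle x,O_1O'_3O''_4x\rangle$. So by (1) and balance,
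$$N=P\otimes I+I\otimes Q$$
with $P$ and $Q$ traceless and linear in $O$.

Suppose that $P$ and $Q$ are both non-zero. Then neither is scalar, so there are vectors $p,q$ with $p,Pp$ independent and $q,Qq$ independent. The space $Z=p\otimes V+V\otimes q$ has dimension $2d-1$. If $N$ kills $p\otimes q'+p'\otimes q$, then
$$Pp\otimes q'+p'\otimes Qq=0\quad\text{in }(V/p)\otimes(V/q).$$
Hence $Z\cap\ker N$ lies in the plane spanned by $p\otimes q$ and $p\otimes Qq-Pp\otimes q$. It does not contain $p\otimes q$. So $N$ has rank at least $2d-2>d$, a contradiction.

Thus $|P|^2|Q|^2=0$ on the manifold of orthonormal pairs $(u,v)$. This manifold is real analytic, and it is connected since $d\ge3$. So one of $P,Q$ vanishes on all of it. The matrices $uv^T$ span the traceless matrices, and the claim follows.

By the claim, we may renumber the first three factors so that $3$ is linked to neither $1$ nor $2$. Let $\rho_S$ be the partial trace of $xx^T$ onto the factors in $S$. Using (1) and balance, we find $\rho_{123}=\rho_{12}\otimes I/d$. But $\rho_{123}$ has the same rank as $\rho_4=I/d$, namely $d$. So $\rho_{12}$ has rank one, and $x=z\otimes z'$ with $z,z'$ unit vectors. Balance says that $\sqrt d\,z$ and $\sqrt d\,z'$ are orthogonal matrices. ∎

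## 4. Understanding $W$ on a random graph

We keep the setting of proposition 1.2, and we may assume $D>0$. Put $Y=|W(G)|^2$. Let $X_\ell$ be the number of cycles of length $\ell$ in $G$, so that $G$ is simple exactly when $X_1=X_2=0$. Define
$$\lambda_\ell=\frac{(d-1)^\ell}{2\ell},\qquad \eta_\ell=\frac{d+(-1)^\ell(d+2)}{2(d-1)^{\ell-1}}.$$
Then $\eta_1=-1$, $\eta_\ell>-1$ for $\ell\ge2$, and $\sum\lambda_\ell\eta_\ell^2<\infty$.

**Lemma 4.1.** *As $n\to\infty$,*
$$\frac{\mathbb EY^2}{(\mathbb EY)^2}\to\frac{D+2}{D}\,\exp\sum_{\ell\ge1}\lambda_\ell\eta_\ell^2.$$

**Lemma 4.2.** *Let $q\in\{0,1,2\}$, and give each configuration probability proportional to $Y^q$ (the uniform measure if $q=0$). For fixed $m$, the variables $X_1,\dots,X_m$ converge in law to independent Poisson variables with means $\lambda_\ell(1+\eta_\ell)^q$.*

*Proof of proposition 1.2.* Fix $m\geq 2$ and non-negative integers $j_1,\dots,j_m$ with $j_1=j_2=0$. Let $F$ be the event that $X_\ell=j_\ell$ for all $\ell\le m$. Let $\pi_q$ be its limiting probability in lemma 4.2. The Poisson formula gives
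$$\pi_1^2/\pi_2=\pi_0\exp\sum_{\ell\le m}\lambda_\ell\eta_\ell^2.$$
By Cauchy–Schwarz and lemma 4.1,
$$\mathbb P(Y>0\text{ and }F)\ \ge\ \frac{(\mathbb E\,Y1_F)^2}{\mathbb E\,Y^21_F}\ \longrightarrow\ \frac D{D+2}\,\pi_0\exp\Big(-\sum_{\ell>m}\lambda_\ell\eta_\ell^2\Big).$$
Sum over $j_3,\dots,j_m$ using Fatou's lemma. The numbers $\pi_0$ add up to $e^{-\lambda_1-\lambda_2}$, the limiting probability that $G$ is simple. Divide by it and let $m\to\infty$. ∎

Both lemmas come from a single integral. For $p=2q\in\{0,2,4\}$, put $T=T_p$ and $\tau=\delta^{\otimes q}\in V^{\otimes p}$. For $p=0$ this means $T(x)=x^d$ on $\mathbb R$, with $\tau=1$, $t_0=1$ and $\mathcal M_0=\{\pm1\}$. Then $Y^q$ is the contraction with $T$ on every vertex, the inner product of $V^{\otimes p}$ on every edge, and $\tau$ on every leg.

Let $H$ be a prescribed set of $e$ disjoint pairs of stubs, meeting $v$ vertices. Let $S_p(H)$ be the sum of $Y^q$ over all configurations containing $H$. Contract the $v$ copies of $T$ along $H$ and put $x$ in all their other slots. This gives a polynomial $T_H(x)$, homogeneous of degree $dv-2e$.

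For a standard Gaussian vector $x\in V^{\otimes p}$, Wick's formula and integration by parts give
$$S_p(H)=\frac1{k!}\,\mathbb E\,\partial_\tau^k\big(T_HT^{n-v}\big)(x)=\frac1{k!}\,\mathbb E\,h(x)\,T_H(x)\,T(x)^{n-v}.\tag{7}$$
Here $h(x)$ is a fixed polynomial, equal to $\langle\tau,x\rangle^k$ plus terms of lower degree.

Substitute $x=\sqrt{dn}\,z$. The integrand then carries the factor $e^{n\phi(z)}$, where $\phi(z)=\log|T(z)|-\frac d2|z|^2$. The function $\phi$ is maximal exactly on $\mathcal M_p$. At $z\in\mathcal M_p$, let $M$ be the symmetric operator with
$$\langle y,My'\rangle=T(z,\dots,z,y,y')/T(z).$$
Then $Mz=z$, and
$$\phi(z+y)=\phi(z)-\frac d2\Big(|y|^2-(d-1)\langle y,My\rangle+d\langle z,y\rangle^2\Big)+O(|y|^3).\tag{8}$$

For $p=2$ and $z=I/\sqrt d$, expanding the determinant gives
$$\langle y,My\rangle=\frac{(\operatorname{tr}y)^2-\operatorname{tr}(y^2)}{d-1}.$$
So the spectrum of $M$ is as follows. By symmetry it is the same at every point of $\mathcal M_2$.

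| eigenspace | eigenvalue | multiplicity |
|---|---|---|
| scalar | $1$ | $1$ |
| skew | $\frac1{d-1}$ | $\frac{d(d-1)}2$ |
| symmetric traceless | $-\frac1{d-1}$ | $\frac{(d-1)(d+2)}2$ |

In particular $\operatorname{tr}M^\ell=1+\eta_\ell$. For $p=4$, lemma 3.1 shows that $M$ is a tensor product of two such operators. For $p=0$, we have $M=1$.

In all three cases the multiplicity of the eigenvalue $\frac1{d-1}$ equals $\dim\mathcal M_p$. So the quadratic form in (8) is positive definite normal to $\mathcal M_p$, and Laplace's method applies to (7). It gives
$$S_p(H)=\frac{C_n\,\kappa_p}{(dn)^{e}}\left(\underset{z\in\mathcal M_p}{\operatorname{mean}}\Big[\langle\tau,z\rangle^k\,(\operatorname{sign}T(z))^n\,\frac{T_H(z)}{T(z)^v}\Big]+o(1)\right).\tag{9}$$
Here $C_n>0$ depends on neither $p$ nor $H$, and
$$\kappa_p=t_p^n\,\operatorname{vol}(\mathcal M_p)\Big(\frac{dn}{2\pi}\Big)^{\frac12\dim\mathcal M_p}\prod_{\mu\ne1,\frac1{d-1}}\big(1-(d-1)\mu\big)^{-1/2}.$$
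The product runs over the eigenvalues of $M$ with multiplicity, and $\operatorname{vol}(\mathcal M_0)=2$.

*Proof of lemma 4.1.* The ratio in question is $S_4(\emptyset)S_0(\emptyset)/S_2(\emptyset)^2$.

The map $(z,z')\mapsto z\otimes z'$ is a two-to-one local isometry on $\mathcal M_2\times\mathcal M_2$. The three splittings give disjoint images, since $z\otimes z'$ has rank $1$ across its own splitting and rank $d^2$ across the others. So $\operatorname{vol}(\mathcal M_4)=\frac32\operatorname{vol}(\mathcal M_2)^2$. As $t_4=t_2^2$ and $\dim\mathcal M_4=2\dim\mathcal M_2$,
$$\frac{\kappa_4\kappa_0}{\kappa_2^2}=3\prod_{\mu,\mu'\ne1}\big(1-(d-1)\mu\mu'\big)^{-1/2}=3\exp\sum_{\ell\ge1}\lambda_\ell\eta_\ell^2.$$
Here $\mu,\mu'$ run over the eigenvalues in the table, and the last step expands the logarithm.

It remains to evaluate the mean in (9) for $H=\emptyset$. For $p=0$ it is $1$, because $dn+k$ is even. For $p=2$ it is $d^{-k/2}D$.

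For $p=4$, the points of $\mathcal M_4$ are $d^{-1}g\otimes g'$ with $g,g'\in O(d)$, and the sign of $T$ there is $\det g\det g'$. The number $d\langle\tau,z\rangle$ is $\operatorname{tr}g\operatorname{tr}g'$, $\operatorname{tr}(gg'^T)$ or $\operatorname{tr}(gg')$, according to the splitting. So the mean is $\frac13d^{-k}(D^2+2D)$. Substituting these values proves the lemma. ∎

*Proof of lemma 4.2.* A joint factorial moment of the $X_\ell$ is the sum of $S_p(H)/S_p(\emptyset)$ over ordered families of distinct cycles of prescribed lengths, where $H$ is the union of the family.

If two of the cycles share a vertex, then $e>v$. There are finitely many such shapes, and each has $O(n^v)$ placements. By (9) they contribute $O(1/n)$.

For vertex-disjoint families, the number of placements is asymptotic to the product over the cycles of $(nd(d-1))^\ell/2\ell$. In (9), each cycle contributes the factor
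$$(dn)^{-\ell}\operatorname{tr}M^\ell=(dn)^{-\ell}(1+\eta_\ell)^q,$$
which is constant on $\mathcal M_p$. So the factorial moments converge to those of the stated Poisson variables, and convergence in law follows. ∎

## 5. Understanding graphs of bounded degree

*Proof of part 1 of theorem 1.* A simple graph with all degrees at most $d$ has $K=dn-2|E|$ legs. Let $N_K$ be the number of such graphs with $K$ legs.

We first locate $K$. Between $K/d$ and $K$ vertices carry legs, and an edge can be added between any two of them that are not adjacent. Counting in two ways the pairs of graphs that differ by one edge, we get
$$N_{K-2}\,(dn-K+2)\le K^2N_K,$$
and, for $K\ge d^2$,
$$\frac Kd\Big(\frac Kd-d\Big)N_K\le N_{K-2}\,(dn-K+2).$$
By the first inequality, each fixed value of $K$ has probability $O(1/n)$. By the second, $N_K\le\frac12N_{K-2}$ once $K\ge2d^{3/2}\sqrt n$ and $n$ is large. So for any fixed $k$, almost all our graphs satisfy
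$$k\le K\le4d^{3/2}\sqrt n.\tag{10}$$
Such a graph has a vertex of degree $d$, so $\chi'_\ell\ge\chi'\ge d$. It remains to bound the proportion of *bad* graphs, those that are not $d$-edge-choosable.

Fix the parity of $n$, and fix a large $k\equiv dn\pmod 2$. A product of copies of $\delta$, with one extra factor $\epsilon$ if $n$ is odd, transforms by $\det^n$. On each block of four legs there are three linearly independent pairings. Hence $D\ge3^{\lfloor(k-d)/4\rfloor}$.

Let $K$ satisfy (10). Take a uniform configuration $G$ with $k$ legs, and cut $(K-k)/2$ uniformly chosen edges. The result $G'$ is a uniform configuration with $K$ legs. The expected number of edges of $G$ lying in cycles of length $1$ or $2$ is bounded, so the chance of cutting one is $O(n^{-1/2})$. A subgraph of a $d$-edge-choosable graph is $d$-edge-choosable. Thus propositions 1.1 and 1.2 and lemma 4.2 give, uniformly in $K$,
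$$\mathbb P(G'\text{ is simple and bad})\le\frac2{D+2}+o(1),\qquad \mathbb P(G'\text{ is simple})\ge e^{-\lambda_1-\lambda_2}-o(1).$$

A simple graph arises from $(d!)^n/\omega$ configurations, where $\omega=\prod_v(d-\deg v)!\ge1$. So among the graphs with $K$ legs, the proportion of bad ones is
$$\frac{\mathbb E\,\omega1_{\text{simple and bad}}}{\mathbb E\,\omega1_{\text{simple}}}\le\frac{\big(\mathbb E\,\omega^2\big)^{1/2}\,\mathbb P(G'\text{ is simple and bad})^{1/2}}{\mathbb P(G'\text{ is simple})}.\tag{11}$$

Let $Z$ be the number of vertices of $G'$ with at least two legs, so that $\omega\le(d!)^Z$. Any $2j$ given stubs are all legs with probability at most $(K/dn)^{2j}$. Hence $\mathbb E\binom Zj\le(K^2/2n)^j/j!$, and
$$\mathbb E\,\omega^2\le\exp\big((d!)^2K^2/2n\big).$$
By (10), this is bounded in terms of $d$ alone.

So (11) is at most $C_d\,D^{-1/2}+o(1)$, where $C_d$ does not depend on $k$ or $K$. Letting first $n\to\infty$ and then $k\to\infty$ completes the proof. ∎
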